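\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\hq}{\hat q}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sP}{\mathscr{P}_{{\rm PGL}_n,\fS}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\title{The image of ${\rm SL}_n$ quantum trace maps for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ${\rm SL}_n$ quantum trace maps the reduced stated skein algebra of a triangulated surface to a balanced quantum torus, and is known to be natural under changes of triangulation. We show that it is natural under all cluster mutations, that it is injective, and that its image generates the whole algebra of universally Laurent elements once the eigenvalues of the loops around the punctures are adjoined. This holds for every $n\ge2$ and every surface having a triangulation without self-folded triangles. As applications we prove H.~Kim's two conjectures on the quantum ${\rm SL}_3$-${\rm PGL}_3$ duality map, the injectivity conjecture of L\^e and Yu for surfaces with boundary, and a conjecture of Huang and Wang on skein and cluster algebras.
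\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum ${\rm SL}_n$-${\rm PGL}_n$ duality maps for Fock-Goncharov cluster varieties}

Let $\fS$ be a \emph{generalized marked surface}: a compact oriented surface from which a non-empty finite set of marked points, meeting every boundary circle, has been deleted. The interior marked points are \emph{punctures}, and the others are \emph{boundary points}. Fix $n\ge2$, and put
$$
q=\hq^{2n^2},\qquad R_0=\ZZ[\hq^{\pm1}],\qquad K=\CC(\hq).
$$
An ideal triangulation $\Delta$ determines a quiver with node set $\cV$, and a cluster Poisson chart of the moduli space $\sP$ of framed local systems with pinnings \cite{FG06,GS19}. Every chart obtained from it by mutations is quantized by a quantum torus. Let $\cO^q_{\rm cl}(\sP)$ be the $R_0$-algebra of elements that are Laurent in all these tori. Fock and Goncharov \cite{FG06,FG09} conjectured that it has a basis indexed by the tropical integer points of the dual space $\mathscr{A}_{{\rm SL}_n,\fS}$, a set which $\Delta$ identifies with $\ZZ^\cV$.

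For $n=2$, such a family was built from skein theory in \cite{AK}, and compared with the theta basis of \cite{DM} in \cite{MQ}. For $n=3$ and $\partial\fS=\emptyset$, Kim \cite{K20} used webs to define a quantum duality map $\mathbb{I}^q$. He proved in \cite{K21} that it does not depend on $\Delta$, so its values are Laurent in the charts that come from triangulations. In \cite[\S5.2]{K21} he conjectured that they are Laurent in every chart and form a basis, and announced work in progress with Shen on the latter question.

\begin{theorem}[main application]\label{thm:application}
Let $\fS$ be connected, with a triangulation $\Delta$ without self-folded triangles.
\begin{enumerate}
\item If $n=3$ and $\partial\fS=\emptyset$, the values of $\mathbb{I}^q$ lie in $\cO^q_{\rm cl}(\mathscr{P}_{{\rm PGL}_3,\fS})$ and form an $R_0$-basis of it.
\item For every $n$, the algebra $\cO^q_{\rm cl}(\sP)$ has an $R_0$-basis $(b_\ell)_{\ell\in\ZZ^\cV}$ in which $b_\ell$ has leading term $X^\ell$. At $\hq=1$ it specializes to a basis of $\cO(\sP)$.
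\end{enumerate}
\end{theorem}

\subsection{The image of ${\rm SL}_n$ quantum trace maps}

The quantum trace was constructed by Bonahon and Wong \cite{BW} for $n=2$, by Kim \cite{K20} for $n=3$, and by L\^e and Yu \cite{LY23} in general. It is an algebra homomorphism
$$
\Tr_\Delta:\overline{\cS}(\fS)\to\cZ_\Delta
$$
from the reduced stated skein algebra to the balanced $n$-th root quantum torus. The main theorem of \cite{K21} is its naturality for $n=3$: the maps for two triangulations are related by quantum mutations. L\^e and Yu proved naturality for all $n$ with abstractly defined transition maps, and Kim and Wang \cite{KW} showed that these are compositions of mutations.

Let $\sU\subset\cZ_\Delta$ be the algebra of elements that remain Laurent under every sequence of mutations. For surfaces without punctures, Huang and Wang \cite{HW} proved that the image of $\Tr_\Delta$ lies in $\sU$, and conjectured equality when there are at least two marked points. Equality was known for $n=2$ \cite{Mu,LY22}, for $\hq=1$ \cite{IOS}, and for polygons, by Cao, Huang and Wang \cite{CHW}. For the once-punctured disc with two boundary points, Shen \cite{Sh22} recovered the quantum group from the Weyl group invariants of the quantum cluster algebra. Injectivity was conjectured in \cite[\S1.2]{LY23}, and proved there for $n\le3$ and for polygons.

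We treat all surfaces together. If $\partial\fS\ne\emptyset$, let $\cA$ be $\overline{\cS}(\fS)$ over $R_0$. If $\partial\fS=\emptyset$, let $\cA$ consist of the elements of the skein algebra over $K$ whose quantum trace has coefficients in $R_0$. Each puncture $p$ has central monomials $y_{p,1},\dots,y_{p,n}\in\cZ_\Delta$ with product $1$, the eigenvalues of the loop around $p$. They generate a Laurent polynomial ring $\cC$. The product $W$ of one symmetric group $S_n$ per puncture acts on $\cC$, and $\cC^W$ is the image of a central subalgebra of $\cA$.

\begin{theorem}[main theorem]\label{thm:main}
Let $n\ge2$, and let $\fS$ be connected, with a triangulation $\Delta$ without self-folded triangles.
\begin{enumerate}
\item (Naturality for all seeds.) $\Tr_\Delta(\cA)\subset\sU$.
\item The quantum trace induces an isomorphism of $R_0$-algebras
$$
\cC\otimes_{\cC^W}\cA\ \xrightarrow{\ \sim\ }\ \sU .
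$$
\end{enumerate}
Hence $\cA\cong\sU^W$, where $W$ acts through $\cC$. If $\fS$ has no punctures, then $\cA\cong\sU$.
\end{theorem}

\begin{theorem}[injectivity]\label{thm:inj}
Let $\Delta$ be any ideal triangulation; self-folded triangles are allowed.
\begin{enumerate}
\item If every component of $\fS$ has boundary, then $\Tr_\Delta$ is injective over every commutative domain $R$, for every $\hq\in R^\times$.
\item If $\partial\fS=\emptyset$, then $\Tr_\Delta$ is injective over $K$. For $n\ge4$ it is not injective over $R=\mathbb{F}_2$, $\hq=1$.
\end{enumerate}
\end{theorem}

Part (2) explains the choice of $\cA$ for surfaces without boundary.

In \S\ref{sec:mut} we prove Thm.\ref{thm:main}(1). In \S\ref{sec:hive} we construct a basis of $\cA$ whose leading exponents are given by Knutson-Tao hives. It replaces the web basis of \cite{K20,DS}, which is available only for $n\le3$; hives index classical bases in work of Goncharov and Shen \cite{GS15}. In \S\ref{sec:surj} we prove surjectivity by deforming from $\hq=1$, where a theorem of Shen \cite{Sh20} applies. The difficulty is that the expansion of an element of $\sU$ in our basis could be infinite. We exclude this with a symmetry between the highest and lowest degrees of a quantum trace. Comparison with the classical limit is also used in \cite{GLS,Sh22}, and primality of frozen variables in \cite{CHW}.

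\section{${\rm SL}_n$ quantum trace maps}

Triangulations have no self-folded triangles unless we say otherwise. The ground ring $R$ is a commutative domain with a unit $\hq$. A subscript indicates the ground ring, and the subscript $1$ means $R=\CC$, $\hq=1$.

\subsection{Triangulations, hives and Fock-Goncharov algebras}

Choose a corner of a triangle of $\Delta$. We give the triangle coordinates $(d,y)$, $0\le y\le d\le n$, so that this corner is $(0,0)$ and the sides $y=0$, $y=d$, $d=n$ are in clockwise order. The nodes are the lattice points other than the three vertices. Arrows run from $(d,y)$ to $(d-1,y)$, $(d,y-1)$ and $(d+1,y+1)$, and an arrow along a side has weight $\frac12$. Gluing the triangles gives the quiver of $\Delta$, with signed adjacency matrix $\varepsilon$. Nodes on $\partial\fS$ are frozen, and the others are mutable. For $a,a'\in\mathbb{Q}^\cV$ put
$$
\langle a,a'\rangle={\textstyle\sum}\,\varepsilon_{vw}a_va'_w,\qquad \alpha_k(a)=\langle e_k,a\rangle .
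$$
Extend $a$ by zero at the vertices. Its \emph{rhombus numbers} at the chosen corner are
$$
\rho_{i,y}(a)=a(i,y)+a(i,y+1)-a(i-1,y)-a(i+1,y+1),\qquad 0\le y<i<n .
$$
The rhombus numbers at all corners determine $a$. The \emph{balanced lattice} $\Lambda$ consists of those $a$ for which they are all integers. Equivalently, $a$ is congruent modulo $\ZZ$ to an affine function on each triangle, which is the condition of \cite{K21,LY23}. A \emph{hive} is an element of $\Lambda$ with no negative rhombus number. The algebra $\cZ_\Delta$ has basis $X^a$, $a\in\Lambda$, with $X^aX^{a'}=q^{\langle a,a'\rangle}X^{a+a'}$.

Let $p$ be a marked point and $1\le i<n$. The \emph{row} $(p,i)$ is the list $\rho_{i,0},\dots,\rho_{i,i-1}$, continued through the successive corners at $p$; the side $y=d$ of one corner is the side $y=0$ of the next. Every rhombus lies in one row. The row is cyclic if $p$ is a puncture. Otherwise it has a first member $\rho^0_{p,i}$, adjacent to a boundary arc. Consecutive members $\rho,\rho'$ have short diagonals meeting at a mutable node $k$, and every mutable node occurs in this way. Reading off the arrows gives
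\begin{equation}\label{eq:row}
\rho-\rho'=\alpha_k .
\end{equation}
Define $\pi_{p,i}\in\Lambda$ on each triangle as the sum of the functions $\min(d,i)-id/n$ over its corners at $p$. Its rhombus numbers are $1$ on the row $(p,i)$ and $0$ elsewhere. By eq.\eqref{eq:row}, the $\pi_{p,i}$ form a basis of
$$
\Pi=\{a\in\Lambda:\ \alpha_k(a)=0\text{ for all mutable }k\}.
$$
Call a hive \emph{reduced} if its minimum on every row is $0$. Every $\ell\in\Lambda$ is uniquely $h+m$ with $h$ a reduced hive and $m\in\Pi$. It is a hive exactly when the coefficients of $m$ are non-negative.

Let $|a|_e$ be the sum of the values of $a$ on an arc $e$. We order $\Lambda$ first by $\sum_e|a|_e$, and then lexicographically, with the nodes on arcs coming first. Leading exponents refer to this order. Hives are concave and vanish at the vertices, so only finitely many hives have $\sum_e|h|_e$ below a given bound.

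\subsection{Stated ${\rm SL}_n$-skein algebras}

Let $\cS(\fS)$ be the stated skein algebra of \cite{LS}, and $\overline{\cS}(\fS)$ its quotient by the bad corner arcs \cite{LY23}. We number the states as in \cite{K21}, so that the state $1$ has highest weight. Let $\cO_q$ be the quantized coordinate ring of ${\rm SL}_n$, and ${\bf U}$ Lusztig's divided power algebra. We use the following facts.

\smallskip
(S1) Each boundary arc makes $\cS(\fS)$ an integrable ${\bf U}$-module algebra, and these actions commute \cite{LS}. A vector is \emph{highest} for an arc if all $E_i^{(r)}$, $r>0$, kill it. The bigon has skein algebra $\cO_q$. Its vectors that are highest of weight $\lambda$ for the action on row indices form the dual Weyl module $\nabla(\lambda)$. A basis of $\nabla(\lambda)$ is given by the products of \emph{flag minors} (quantum minors on rows $1,\dots,r$) whose column sets are the columns of a semistandard tableau of shape $\lambda$. The highest vectors of $\nabla(\lambda)$ are the multiples of the product $v_\lambda$ of principal flag minors \cite{APW,PW}.

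\smallskip
(S2) For a $k$-gon, choose oriented corner arcs at $k-1$ vertices. Each gives a copy of $\cO_q$, and multiplication $\cO_q^{\otimes(k-1)}\to\cS(\fS)$ is an equivariant linear isomorphism \cite{LS,LY23}.

\smallskip
(S3) Cutting along $\Delta$ gives a homomorphism $\cS(\fS)\to\bigotimes_t\cS(t)$ into the cotensor product $\cM=\cM(\fS)$. This subalgebra is defined by a gluing condition at each internal arc: the weights on the two copies of the arc correspond, and each $E_i^{(r)}$ on one copy acts as the corresponding $F^{(r)}$ on the other, up to a unit on each weight space. Over $K$, the map $\cS(\fS)\to\cM$ is an isomorphism \cite{LS,BFR}. If every component has boundary, it is injective over every $R$ \cite{LS}. Its image over $R_0$ is then saturated, so it equals $\cM_{R_0}$.

\smallskip
(S4) Let $p$ be a boundary point, and let the right turn around $p$ run from the boundary arc $b'$ to $b$. Parallel copies of it define an equivariant linear map $\kappa_p:\cO_q\to\cS(\fS)$. In $\overline{\cS}(\fS)$, this map kills the ideal generated by the entries above the diagonal, and sends monomials in the diagonal entries to units; see \cite[\S7]{LY23}.

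If $b\ne b'$, then $\kappa_p$ is an algebra homomorphism and (S4) is immediate. If $b=b'$, one uses that this ideal is already generated as a one-sided ideal, so the entry in question can be taken to be the innermost strand. By the height exchange relation, a bad or diagonal innermost strand can be raised above all others. The cost is a unit, and terms in which its states have moved further in the bad direction. Induction on the states gives the assertion.

\smallskip
Let $\cM_+\subset\cM$ be the subalgebra of vectors highest for all boundary arcs. We put $\cA_R=\overline{\cS}(\fS)_R$ if $\fS$ has boundary, and $\cA_R=\cM_R=\cM_{+,R}$ otherwise. Prop.\ref{prop:hive} will show that $\cA_{R_0}$ is the algebra $\cA$ of the introduction.

Over $K$, (S2) and the Peter-Weyl theorem show that the vectors of $\cM_+(t)$ with weights $\lambda,\mu,\nu$ form a space of dimension $\dim(V_\lambda\otimes V_\mu\otimes V_\nu)^{\bf U}$. Suppose we choose such a vector $x_t$ in each triangle, with corresponding weights $\lambda_e$ on the two copies of each internal arc. Summing over dual bases of the $V_{\lambda_e}$ gives a \emph{spin network} in $\cM_+$ with \emph{colors} $\lambda_e$. Its weights at $e$ are weights of $V_{\lambda_e}$, and its component of top weight is $\bigotimes_tx_t$.

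\subsection{${\rm SL}_n$ quantum trace maps}

The map $\Tr=\Tr_\Delta$ is the composition of cutting with the quantum traces of the triangles. In particular it is defined on $\cM$. Here cutting embeds $\Lambda$ in the balanced lattice of the cut surface, preserving the form.

An \emph{ideal} is a non-empty subset $I$ of $\{0\le y\le d\le n-1\}$ that is closed downward in the product order. Put $a_I={\bf 1}_I+d/n-1$. Consider the left turn from the side $y=0$, with state $s$, to the side $y=d$, with state $s'$. By \cite[Thm.10.5]{LY23} its trace is
\begin{equation}\label{eq:left}
L_{ss'}={\textstyle\sum}_I\,X^{a_I},
\end{equation}
summed over the ideals with $n+1-s$ points on $y=0$ and $n+1-s'$ points on $y=d$. The paths in that theorem are the boundaries of our ideals. For $n=3$ this is the formula (QT2) of \cite{K21}. The matrix $L$ is upper triangular. The matrix of the right turn is its \emph{mirror image}, obtained by the substitutions
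$$
y\mapsto d-y,\qquad a\mapsto-a,\qquad s\mapsto n+1-s,
$$
and is lower triangular. The exponents on a side record the weight at that side, with the nodes corresponding to the simple roots. We identify weights with exponents in this way.

\section{Quantum coordinate change for arbitrary mutations}\label{sec:mut}

\subsection{Quantum mutations for the balanced algebras}

We keep the lattice $\Lambda$ fixed. Mutation at $k$ replaces $e_k$ by $-e_k$, and every other $e_j$ by $e_j+[\varepsilon_{jk}]_+e_k$. The coordinate change of \cite{K21,KW}, from the new seed to the old, is then
$$
\mu_k(X^a)=X^a\,F(X^{e_k};\alpha_k(a)),\qquad F(x;m)={\textstyle\prod}_{r=1}^{|m|}\bigl(1+q^{(2r-1){\rm sgn}(m)}x\bigr)^{{\rm sgn}(m)} .
$$
It is defined in every seed, since $\alpha_k$ stays integral on $\Lambda$. The algebra $\sU$ is the intersection of the tori of all seeds, and $\cO^q_{\rm cl}(\sP)$ is its part with exponents in $\ZZ^\cV$. By \cite{KW}, the maps $\Tr_\Delta$ for different $\Delta$ are related by compositions of such mutations, so $\sU$ does not depend on $\Delta$.

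The algebra $\mathcal{L}_k=\cZ_\Delta\cap\mu_k(\cZ_\Delta)$ is spanned by the elements $X^aF(X^{e_k};[\alpha_k(a)]_+)$. In particular it contains
\begin{equation}\label{eq:Lk}
X^a\ \text{ if }\alpha_k(a)\le0,\qquad X^a+X^{a+e_k}\ \text{ if }\alpha_k(a)=1 .
\end{equation}
Membership in $\mathcal{L}_k$ is a divisibility condition, which is unchanged if $\Lambda$ is enlarged. The polynomials $F(x;m)$, $m>0$, have constant term $1$. So if an element of $\sU_K$ has coefficients in a subring $R\supset R_0$ in one seed, it has them in every seed. If $R$ is the local ring $O$ of $\CC[\hq]$ at $\hq=1$, its specialization therefore lies in $\sU_1$.

\begin{lemma}[upper bound]\label{lem:upper}
$\sU_K=\bigcap_k\mathcal{L}_k$, where $k$ runs over the mutable nodes of $\Delta$.
\end{lemma}

\begin{proof}
We follow the reduction sketched in \cite[\S5.2]{K21}, where it is credited to Shen. Adjoin to $\Lambda$ a vector $f_j$ for each mutable $j$, with $\langle a,f_j\rangle=-a_j$ and $\langle f_i,f_j\rangle=0$. The $f_j$, together with a basis of the common kernel of the $\alpha_k$, form a basis of the larger lattice. In this basis the $e_k$ are the columns of the exchange matrix of a compatible pair. Its quantum exchange relations are $\mu_k(X^{-f_k})=X^{-f_k}+X^{-f_k+e_k}$, so its seeds have the same tori as ours for the larger lattice. By \cite[Thm.5.1]{BZ}, the intersection of the initial and adjacent tori of a quantum seed equals the intersection of all of them. Now intersect with the fraction field of $\cZ_\Delta$, which all $\mu_k$ preserve.
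\end{proof}

\subsection{Naturality for all seeds}

The following argument pairs off paths in a network, as in \cite{SS,KW,HW}.

\begin{proof}[Proof of Thm.\ref{thm:main}(1)]
We may work over $K$, and must show that $\Tr(\cM)\subset\mathcal{L}_k$ for each mutable $k$. Cut along every arc that does not contain $k$. We are reduced to a triangle with $k$ in its interior, or a quadrilateral with $k$ on its diagonal. By (S2) it suffices to treat left-turn corner arcs. We use eq.\eqref{eq:Lk}.

Let $k=(d,y)$ be interior to a triangle, and write ${\bf 1}$ for ${\bf 1}_I$. Then
$$
\alpha_k(a_I)=\bigl[{\bf 1}(d-1,y)+{\bf 1}(d,y-1)-{\bf 1}(d-1,y-1)\bigr]-\bigl[{\bf 1}(d+1,y)+{\bf 1}(d,y+1)-{\bf 1}(d+1,y+1)\bigr].
$$
This is at most $1$. It equals $1$ exactly when $I$ contains both lower neighbors of $k$ and neither upper neighbor. In that case adding or removing $k$ gives another ideal with the same states and the same $\alpha_k$. So the terms of eq.\eqref{eq:left} with $\alpha_k=1$ come in pairs $X^a+X^{a+e_k}$.

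Now let $k$ lie on the diagonal. If the arc does not cross the diagonal, then $k=(n,y)$ and $\alpha_k(a_I)={\bf 1}(n-1,y)-{\bf 1}(n-1,y-1)\le0$. If it does, its trace is a sum over pairs of ideals $I,I'$ that agree on the diagonal. The node $k$ is $(i,i)$ in the first triangle and $(i,0)$ in the second. By eq.\eqref{eq:row},
$$
\alpha_k=\bigl[{\bf 1}_I(i,i-1)-{\bf 1}_I(i+1,i)\bigr]-\bigl[{\bf 1}_{I'}(i,1)-{\bf 1}_{I'}(i+1,1)\bigr],
$$
and both brackets are $0$ or $1$. Suppose $\alpha_k=1$. Then $(i,i-1)\in I$ and $(i+1,i)\notin I$. It follows in turn that $(i+1,i+1)\notin I$, $(i+1,0)\notin I'$, $(i+1,1)\notin I'$ and $(i,1)\notin I'$. So $k$ can be added to, or removed from, both ideals, and the terms pair off again.
\end{proof}

\section{Hive bases and injectivity}\label{sec:hive}

\subsection{The base case: an ideal triangle}

Let $b$ be the side $d=n$ of a triangle $t$. By (S2), $\cS(t)=\cO_q\cdot\cO_q$, where the first factor is generated by the left turns from $y=0$ to $y=d$, and the second by the right turns from $b$ to $y=d$. A vector $x$ that is highest of weight $\mu$ for $b$ lies in $\cO_q\cdot\nabla(\mu)$. Let $x_0\cdot v_\mu$ be its component in $\cO_q\cdot v_\mu$. The right-turn matrix is lower triangular, so only its principal flag minors are non-zero. Hence
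\begin{equation}\label{eq:factor}
\Tr(x)=\Tr(x_0)\,X^c,
\end{equation}
where $c$ is a function of $y$ alone, which restricts to $\mu$ on $b$.

The rhombus numbers at the corner $(n,0)$ are
$$
\sigma_{d,y}(a)=a(d,y)+a(d+1,y+1)-a(d,y+1)-a(d+1,y),\qquad 0\le y<d<n .
$$
They vanish on $c$. The $\sigma_{n-1,y}$ are the first members of their rows in $t$.

\begin{lemma}\label{lem:triangle}
\begin{enumerate}
\item If $x$ is highest for $b$, all exponents of $\Tr(x)$ satisfy $\sigma_{n-1,y}\ge0$.
\item If $0\ne x\in\cM_+(t)$, then $\Tr(x)\ne0$ and its leading exponent is a hive.
\item Over $K$, every hive on $t$ occurs in this way.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use eq.\eqref{eq:factor} and $\sigma_{n-1,y}(a_I)={\bf 1}_I(n-1,y)-{\bf 1}_I(n-1,y+1)\ge0$.

(2) We may assume that $x$ is a weight vector, so $x\in\nabla(\lambda)\cdot\nabla(\mu)$. Take a component of $x$ whose weight in the second factor is maximal. Since $x$ is highest for the side $y=d$, this component is highest in the second factor. By (S1), $x_0\ne0$.

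We compute the leading term of the flag minor of $L$ with columns $J=\{j_1<\dots<j_r\}$. Let $N(y)=\#\{j\in J:j\le n-y\}$. The largest ideal in $L_{ss'}$ is $\{d\le n-s,\ y\le n-s'\}$. So a non-zero product $\prod_mL_{m,j_{\tau(m)}}$, $\tau\in S_r$, has a coordinatewise largest exponent, namely
$$
\#\{m\le n-d:\ j_{\tau(m)}\le n-y\}+r(d/n-1).
$$
This is at most
$$
a_J=\min(n-d,N(y))+r(d/n-1),
$$
with equality for $\tau={\rm id}$. If $\tau\ne{\rm id}$, let $m$ be the first index that it moves. Triangularity gives $j_m\ge\tau^{-1}(m)>m$, so $(n-m,n-j_m)$ is a node, and the inequality is strict there. Thus the minor has leading term $X^{a_J}$, up to a unit. Moreover
$$
\sigma_{d,y}(a_J)={\bf 1}[N(y)\ge n-d]-{\bf 1}[N(y+1)\ge n-d]\ge0 .
$$

For a semistandard tableau, the leading exponent $a$ of the product of minors is the sum of the $a_J$ over its columns. Up to a constant, $a(d,y)-a(d+1,y)$ counts the columns with at least $n-d$ entries $\le n-y$. These numbers are the Gelfand-Tsetlin pattern of the tableau. So the basis of $\nabla(\lambda)$ has distinct leading exponents. By eq.\eqref{eq:factor}, $\Tr(x)\ne0$, and its leading exponent satisfies all the inequalities $\sigma_{d,y}\ge0$. The same argument applies with either other side in place of $b$, and gives the remaining inequalities.

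(3) By \cite{KT} (see also \cite{GS15}), the number of hives with boundary values $\lambda,\mu,\nu$ is $\dim(V_\lambda\otimes V_\mu\otimes V_\nu)^{\bf U}$. By (2), the corresponding weight space has this many distinct leading exponents.
\end{proof}

\subsection{The hive basis}

\begin{lemma}\label{lem:lead}
If $0\ne x\in\cM_+$, then $\Tr(x)\ne0$ and its leading exponent is a hive. This also holds for triangulations with self-folded triangles.
\end{lemma}

\begin{proof}
We may assume $R$ is a field. Write $x=\sum_\mu x_\mu$ according to the weights on all arcs, and let $\mu$ be the largest weight that occurs. By the gluing condition, applying $E_i^{(r)}$ to $x_\mu$ on one copy of an internal arc gives, up to a unit, $F^{(r)}$ applied on the other copy to a component of larger weight. So the result is zero, and $x_\mu\in\bigotimes_t\cM_+(t)$.

By Lem.\ref{lem:triangle}, each weight space of $\cM_+(t)$ has a basis whose leading exponents are distinct hives. The same is then true of their tensor product. Finally, $\Tr(x_\mu)$ is the part of $\Tr(x)$ with exponents $\mu$ on the arcs.
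\end{proof}

\begin{proposition}[hive basis]\label{prop:hive}
For each hive $h$ there is a unique $b_h\in\cM_{+,R_0}$ whose trace is $X^h$ plus terms whose exponents are not hives. It has leading exponent $h$. Over $K$ it is a combination of spin networks whose colors are at most $h$ on the internal arcs and equal to $h$ on the boundary arcs. The $b_h$ form a basis of $\cM_{+,R}$ for every $R$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lem.\ref{lem:lead}. By Lem.\ref{lem:triangle}(3) there is a spin network $x_h$ with leading term $X^h$. Any other hive $h'$ in its trace is coordinatewise at most $h$ on the arcs, and equal to $h$ on the boundary. Subtracting multiples of such $x_{h'}$, in decreasing order, gives $b_h$ over $K$. All of this takes place over $\mathbb{Q}(\hq)$, and $R_0$ is factorial.

Choose a scalar $\gamma$ such that $\gamma b_h$ is a primitive vector of the free $R_0$-module $\bigotimes_t\cS(t)$. Then $\gamma\in R_0$, as it is the coefficient of $X^h$. If a prime of $R_0$ divided $\gamma$, reduction modulo this prime would give a non-zero element of $\cM_+$ with no hive exponent. This contradicts Lem.\ref{lem:lead}, so $\gamma$ is a unit.

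For any $x\in\cM_{+,R}$, let $\gamma_h$ be the coefficient of $X^h$ in $\Tr(x)$. Then $x-\sum\gamma_hb_h$ has no hive exponent, so it is zero.
\end{proof}

\subsection{Injectivity}

For $n=2$ the next lemma is related to the comparison with Muller's algebra in \cite{LY22}.

\begin{lemma}[localization]\label{lem:local}
Suppose every component of $\fS$ has boundary. For each $x\in\overline{\cS}(\fS)$ there is a product $u$ of units $\kappa_p(v_\mu)$ such that $xu$ is the image of a vector of $\cS(\fS)$ that is highest for all boundary arcs.
\end{lemma}

\begin{proof}
Lift $x$ to $\cS(\fS)$, and treat the boundary arcs $b$ one at a time. Let $p$ and $b'$ be as in (S4). Let $N$ be the module generated by the weight components of $x$ under the algebra ${\bf U}^+$ of $b$.

The dual of $\nabla(\mu)$ is the quotient of ${\bf U}^+$ by the left ideal generated by the $E_i^{(r)}$ with $r>\mu_i$ \cite[1.20]{APW}. For $\mu$ sufficiently dominant, it therefore has a ${\bf U}^+$-linear map to $N$ sending its generator to any given component of $x$. Equivalently, $N\otimes\nabla(\mu)$ contains a highest vector
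$$
x\otimes v_\mu+{\textstyle\sum}_jx_j\otimes v_j,
$$
where the $v_j$ have lower weight than $v_\mu$. Apply $\kappa_p$ to the second factor and multiply. The result is highest for $b$. This remains true if $b'=b$: since $\nabla(\mu)$ is highest for the other action, $\kappa_p$ intertwines the raising operators up to a character.

The result is still highest for the arcs already treated, because $N$ and $\kappa_p(\nabla(\mu))$ are. By (S4), the $\kappa_p(v_j)$ vanish in $\overline{\cS}(\fS)$, so its image there is $x\,\kappa_p(v_\mu)$.
\end{proof}

\begin{proof}[Proof of Thm.\ref{thm:inj}]
(1) Suppose $\Tr(x)=0$, and let $x'$ be the highest vector given by Lem.\ref{lem:local}. Then $\Tr(x')=0$, so $x'=0$ by (S3) and Lem.\ref{lem:lead}. Since $u$ is a unit, $x=0$.

(2) Injectivity over $K$ follows from (S3) and Lem.\ref{lem:lead}. Now take $R=\ZZ$, $\hq=1$, and let $\gamma$ belong to a free basis of the fundamental group. The skein algebra is spanned by links, and $\Tr$ sends a link to a signed product of trace functions. With a suitable sign, $x=[\gamma]^2\pm[\gamma^2]$ has trace $\pm2\,{\rm tr}(\wedge^2\gamma)$. So $x$ lies in the kernel over $\mathbb{F}_2$.

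If $x$ were divisible by $2$, then ${\rm tr}(\wedge^2\gamma)$ would be an integer polynomial in trace functions. This identity would hold on all complex representations, since a generic one lies in the chart of $\Delta$, and hence also in characteristic $2$. Evaluate it in characteristic $2$ on $\tau\oplus\tau\oplus{\bf 1}^{n-4}$, where $\tau$ is an ${\rm SL}_2$-representation. All trace functions are constant, whereas ${\rm tr}(\wedge^2\gamma)$ is $({\rm tr}\,\tau(\gamma))^2$ plus a constant. This is a contradiction, so $x\ne0$ over $\mathbb{F}_2$.
\end{proof}

From now on we identify $\cA$ and $\cM_+$ with their images in $\cZ_\Delta$.

\subsection{Peripheral elements}\label{subsec:periph}

The $s$-th diagonal entry of the right-turn matrix has exponent ${\bf 1}[d\ge s]-d/n$. The sum of the first $i$ of these is $\min(d,i)-id/n$.

For a boundary point $p$, put $u_{p,i}=\kappa_p(v_{\omega_i})\in\cM_+$. It is a unit of $\cA$, so its trace is a monomial. Multiplying triangular matrices at $\hq=1$ shows that $u_{p,i}=X^{\pi_{p,i}}$, up to a unit scalar.

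For a puncture $p$, put $y_{p,s}=X^{\pi_{p,s}-\pi_{p,s-1}}$, where $\pi_{p,0}=\pi_{p,n}=0$. These monomials are central. Let $z_{p,i}$ be the right-turning loop around $p$, colored by the $i$-th exterior power. We claim that
\begin{equation}\label{eq:z}
z_{p,i}={\textstyle\sum}_{|J|=i}\ {\textstyle\prod}_{s\in J}\ y_{p,s}.
\end{equation}
The argument is that of \cite[\S5.1]{K21}. By \cite[Thm.1.2]{CKKO}, the heights of the segments of the loop can be ordered in each triangle compatibly across all arcs. Cutting then writes $z_{p,i}$ as a sum of products of quantum minors; in particular $z_{p,i}\in\cM_{+,R_0}$. By triangularity, the index set can move in only one direction along the loop, so only constant index sets $J$ contribute. Each gives a power of $\hq$ times $\prod_{s\in J}y_{p,s}$. This power is $1$, because $z_{p,i}$ is invariant under reversal of heights, and $\Tr$ turns this reversal into the anti-involution that inverts $\hq$ and fixes all $X^a$ \cite{LY23}. Thus $\cC^W$ is the polynomial ring in the $z_{p,i}$, and $z_{p,i}$ has leading exponent $\pi_{p,i}$.

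For $\ell=h+m$, with $h$ a reduced hive and $m\in\Pi$, define
$$
b_\ell'=X^mb_h .
$$
It has leading exponent $\ell$, with a unit coefficient. Let $\cB$ be the algebra generated by $\cA$ and the $X^m$, $m\in\Pi$. By Thm.\ref{thm:main}(1) and eq.\eqref{eq:Lk}, $\cB\subset\sU$.

\begin{proposition}\label{prop:B}
For every $R$, the $b'_\ell$, $\ell\in\Lambda$, form a basis of $\cB$, and $\cC\otimes_{\cC^W}\cA\to\cB$ is an isomorphism.
\end{proposition}

\begin{proof}
Consider the products of a monomial in the $z_{p,i}$ and $u_{p,i}$ with a $b_h$, where $h$ is reduced. Their leading exponents run through all hives once, with unit coefficients. So they form a basis of $\cM_+$.

The exponents of $b_h$ agree on the frozen nodes, so $b_h$ commutes with each $X^m$ up to a power of $\hq$. By Lem.\ref{lem:local}, allowing negative powers of the $u_{p,i}$ therefore gives a basis of $\cA$. Hence $\cA$ is free over $\cC^W$, on the products of a Laurent monomial in the $u_{p,i}$ with a reduced $b_h$. The resulting basis of $\cC\otimes_{\cC^W}\cA$ maps to the $b'_\ell$, up to units. These are independent, since their leading exponents are distinct.
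\end{proof}

\section{The image of ${\rm SL}_n$ quantum trace maps}\label{sec:surj}

It remains to prove $\sU=\cB$. It suffices to do so over $K$: the leading coefficients of the $b'_\ell$ are units, so a $K$-combination of them that lies in $\cZ_{\Delta,R_0}$ has coefficients in $R_0$. It also suffices to treat one triangulation. Indeed, $\Pi$ is the same in all seeds and mutations fix the $X^m$, $m\in\Pi$, so $\cB_K$ does not depend on $\Delta$ by \cite{KW}.

\subsection{The classical statement}

Let $G={\rm SL}_n(\CC)$, with maximal torus $H$, and let $P$ be the set of punctures. Let $Y\cong G^r$ be the variety of $G$-local systems on $\fS$ trivialized along each boundary arc, or at one base point if $\partial\fS=\emptyset$. Let $\Gamma$ be a product of maximal unipotent subgroups, one for each boundary arc, or let $\Gamma=G$ if $\partial\fS=\emptyset$. We fix a spin structure to account for signs. At $\hq=1$, (S2) and the gluing condition give $\cM_{+,1}=\cO(Y)^\Gamma$. The trace is evaluation on the local system built from the turn matrices. This local system has a framing and pinnings whose cluster coordinates are the $X^{e_v}$ \cite{FG06,GS19,LY23}.

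\begin{lemma}\label{lem:codim}
Outside a subset of $Y$ of codimension at least $2$, the holonomies $\gamma_p$ around the punctures are regular, and the map $Y\times G^P\to G^P$ given by $(g_p\gamma_pg_p^{-1})_p$ is smooth.
\end{lemma}

\begin{proof}
The non-regular elements have codimension $3$ in $G$ \cite{St}, so it suffices to bound the locus where the map is not smooth. If $\fS$ has boundary, the $\gamma_p$ are some of the factors of $G^r$, and this locus is empty.

Otherwise $r\ge2$. The cokernel of the differential is the second cohomology of the adjoint local system relative to the ends. By duality, it vanishes unless the local system centralizes a non-zero element of $\mathfrak{sl}_n$. The centralizers of such elements fall into finitely many conjugacy classes, each of codimension at least $2$ in $G$. So this locus has codimension at least $2(r-1)$.
\end{proof}

We use Shen's theorem \cite[Thm.1.1]{Sh20}: the classical functions that are Laurent in all cluster Poisson charts are exactly the regular functions on $\sP$. The passage through the Grothendieck-Springer resolution below is also modeled on \cite{Sh20}.

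\begin{proposition}\label{prop:classical}
$\sU_1=\cB_1$.
\end{proposition}

\begin{proof}
Let $Y^\circ\subset Y$ be the open set where no $u_{p,i}$ vanishes, and let
$$
\widetilde Y=Y^\circ\times_{(H/S_n)^P}H^P .
$$
It is finite and flat over the smooth variety $Y^\circ$, hence Cohen-Macaulay. By Prop.\ref{prop:B}, $\cO(\widetilde Y)^\Gamma=\cC\otimes_{\cC^W}\cA_1=\cB_1$.

For a regular element of $G$, an ordering of the eigenvalues is the same as an invariant flag. So over the locus where all $\gamma_p$ are regular, $\widetilde Y$ is the pullback of the Grothendieck-Springer resolution. The total space of this resolution is smooth, and its map to $G$ is equivariant. By Lem.\ref{lem:codim}, $\widetilde Y$ is therefore smooth outside codimension $2$. Hence $\widetilde Y$ and $\cB_1$ are normal.

Each boundary arc carries a $\Gamma$-invariant decorated flag, which we place at one of its ends. The conditions $u_{p,i}\ne0$ say that the flags at the two ends of every boundary arc are transverse. These data determine pinnings. Together with the flags at the punctures, they give a $\Gamma$-invariant morphism to $\sP$ from the part of $\widetilde Y$ over the regular locus.

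Let $f\in\sU_1$ have exponents in $\ZZ^\cV$. By Shen's theorem it pulls back to an invariant regular function on this part. By normality and Lem.\ref{lem:codim}, the pullback extends to $\widetilde Y$, giving an element of $\cB_1$. A generic point of the torus gives a local system with distinct eigenvalues $y_{p,s}$, and evaluating there shows that this element is $f$.

In general, $\sU_1$ is graded by $\Lambda/\ZZ^\cV$, a group killed by $n$. Each $b'_\ell$ is homogeneous: its exponents are congruent on the arcs, and this determines their class. If $f\in\sU_1$ is homogeneous, choose $b'_\ell$ of the opposite class. Then $fb'_\ell$ and $f^n$ lie in $\cB_1$. By normality, $f\in\cB_1$.
\end{proof}

\subsection{Surfaces without punctures}

In this subsection $\fS$ has no punctures, so $\cB=\cA$. For $f\ne0$, let $\nu_{p,i}(f)$ be the minimum of $\rho^0_{p,i}$ on the exponents of $f$. This is a valuation. It is non-negative on $\cM_+$ by Lem.\ref{lem:triangle}(1). Its value is $1$ on $u_{p,i}$, and $0$ on the other $u_{p',i'}$.

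\begin{lemma}\label{lem:prime}
Each $u_{p,i}$ is prime in $\cM_{+,1}$.
\end{lemma}

\begin{proof}
It suffices to show that it is prime in the factorial ring $\cO(Y)$. It is a minor of the holonomy $\gamma$ of the corner arc at $p$. If $\fS$ has more than one boundary arc, then $\gamma$ can be taken as a factor of $G^r$, and minors are prime in $\cO(G)$.

Otherwise $G$ acts on $Y=G^{2g}$ by conjugation, and $u_{p,i}$ is a highest vector of weight $\omega_i+\omega_{n-i}$. Its prime factors are highest vectors whose weights are dominant and lie in the root lattice. As $\omega_i$ is not in the root lattice, all but one of them have weight $0$. So if $u_{p,i}$ is not prime, it has a non-constant $G$-invariant factor.

On the divisor of this factor, no flag $F$ satisfies $F_i\oplus\gamma F_{n-i}=\CC^n$. But such a flag exists when $\gamma$ has a cyclic vector $v$. For $i\le n/2$, let $F_i$ be spanned by $v,\gamma^2v,\dots,\gamma^{2i-2}v$, and let $F_{n-i}\supset F_i$ be a complement of $\gamma^{-1}F_i$. The case $i>n/2$ is symmetric. So $\gamma$ is non-regular along a divisor. This contradicts Lem.\ref{lem:codim} for the once-punctured surface of genus $g$.
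\end{proof}

\begin{lemma}\label{lem:nu}
An element of $\cA_1$ on which all $\nu_{p,i}$ are non-negative lies in $\cM_{+,1}$.
\end{lemma}

\begin{proof}
The rank of $\Pi$ equals the number of frozen nodes, so the $\alpha_k$ for mutable $k$ are linearly independent. Choose a rational $a$ with all $\alpha_k(a)<0$. By eq.\eqref{eq:row}, its rhombus numbers increase strictly along every row. After adding an element of $\Pi\otimes\mathbb{Q}$, we have $\rho^0_{p,i}(a)=0$, with all other rhombus numbers positive. So the hyperplane $\rho^0_{p,i}=0$ contains $|\cV|-1$ linearly independent hives.

The corresponding $b_h$ are algebraically independent modulo the prime ideal $\mathfrak{p}=\{\nu_{p,i}>0\}$ of $\cM_{+,1}$. Indeed, a non-zero polynomial in them has its leading exponent in this hyperplane. As $\cM_{+,1}$ has transcendence degree at most $|\cV|$, the ideal $\mathfrak{p}$ has height one. It contains the prime element $u_{p,i}$, so $\mathfrak{p}=(u_{p,i})$. Thus $\nu_{p,i}$ is the order of divisibility by $u_{p,i}$. Since $\cA_1$ is the localization of $\cM_{+,1}$ at these elements, the lemma follows.
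\end{proof}

\begin{proposition}\label{prop:unpunctured}
If $\fS$ has no punctures, then $\sU_K=\cA_K$.
\end{proposition}

\begin{proof}
Both sides turn disjoint unions into tensor products, by Lem.\ref{lem:upper}, so we may take $\fS$ connected. Let $F_N$ be the space of $f\in\sU_K$ whose exponents $a$ satisfy $\sum_e|a|_e\le N$ and $\rho^0_{p,i}(a)\ge0$ for all $p,i$. It contains $b_h$ for every hive with $\sum_e|h|_e\le N$.

A finite-dimensional subspace of $F_N$ has a basis with coefficients in $O$ that remains independent at $\hq=1$. The specializations lie in $\sU_1$ and satisfy the same conditions on exponents. By Prop.\ref{prop:classical} and Lem.\ref{lem:nu} they lie in $\cM_{+,1}$, and so in the span of the same $b_h$. Comparing dimensions shows that these $b_h$ span $F_N$. Finally, every element of $\sU_K$ lies in some $F_N$ after multiplication by a monomial in the units $u_{p,i}$.
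\end{proof}

\subsection{Surfaces with punctures}

We choose $\Delta$, a set $E$ of internal arcs, and a linear function $\deg$ on $\Lambda$.

\smallskip
\emph{Case 1: $\fS$ is not a once-punctured disc.} Choose $\Delta$ so that the set $E$ of arcs with both ends at punctures reaches every puncture, and put $\deg a=\sum_{e\in E}|a|_e$. If $\partial\fS=\emptyset$, any $\Delta$ will do. If there is boundary and one puncture, start with an essential loop at the puncture. If there is boundary and several punctures, join them in a chain and join both ends of the chain to the boundary. In both situations every puncture already has valence at least $2$, so no completion has a self-folded triangle.

\smallskip
\emph{Case 2: $\fS$ is a once-punctured disc.} Let $E$ consist of one arc from the puncture to each boundary point. Put $\deg a=\sum_{e\in E}|a|_e-\frac12\sum_b|a|_b$, where $b$ runs over the boundary arcs.

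\smallskip
In both cases the surface $\fS_E$ cut along $E$ has no punctures. For a boundary point, $\deg\pi_{p,i}=0$. For a puncture, $\deg\pi_{p,i}=\deg\pi_{p,n-i}$, and the degree of $y_{p,s}$ decreases strictly with $s$. Write $\deg^+f$ and $\deg^-f$ for the largest and smallest degrees of the exponents of $f$. The \emph{top} and \emph{bottom parts} of $f$ are the sums of its terms of these degrees. By Prop.\ref{prop:hive}, $\deg^+b_h=\deg h$.

\begin{lemma}[symmetry of degrees]\label{lem:sym}
Over any $R$, every non-zero $x\in\cA$ satisfies $\deg^-x=-\deg^+x$.
\end{lemma}

\begin{proof}
We first show $\deg^-b_h\ge-\deg h$. By Prop.\ref{prop:hive} it suffices to consider a spin network over $K$ with colors $\lambda\le h$, equal to $h$ on the boundary. Every weight $\mu$ of $V_\lambda$ satisfies $|\mu|\ge-|\lambda|$, which settles Case 1.

In Case 2, apply eq.\eqref{eq:factor} in each triangle, with the puncture at $(0,0)$. Let $e$ and $e'$ be the sides $y=0$ and $y=d$. The element $x_0$ is a matrix coefficient of the module of color $\lambda_e$, and $|c|_{e'}=|\lambda_b|$. So every exponent $a$ satisfies $|a|_{e'}\ge|\lambda_b|-|\lambda_e|$. Summing over the triangles gives
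$$
\deg a\ge{\textstyle\frac12\sum}_b|\lambda_b|-{\textstyle\sum}_{e\in E}|\lambda_e|\ge-\deg h .
$$

The $u_{p,i}$ have degree $0$, so by Lem.\ref{lem:local} we may assume $x=\sum\gamma_hb_h$. Each $\gamma_h$ is the coefficient of $X^h$ in $x$. Hence $\deg^+x=\max\{\deg h:\gamma_h\ne0\}$ and $\deg^-x\ge-\deg^+x$.

The mirror image exchanges left and right turns and negates exponents. So the proofs of Lem.\ref{lem:triangle}--\ref{lem:local}, and the argument just given, also apply with lowest vectors in place of highest ones and with smallest exponents in place of leading ones. This gives $\deg^+x\le-\deg^-x$.
\end{proof}

For $\ell=h+m$ as in \S\ref{subsec:periph}, the element $b'_\ell$ thus has extreme degrees
$$
d^+(\ell)=\deg m+\deg h,\qquad d^-(\ell)=\deg m-\deg h,
$$
over every $R$. The top parts of the $b'_\ell$ have distinct leading exponents $\ell$, so they are linearly independent.

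\begin{lemma}\label{lem:bottom}
Over any $R$, the bottom parts of the $b'_\ell$ are linearly independent.
\end{lemma}

\begin{proof}
Consider finitely many $\ell=h+m$ with the same value $d^-(\ell)$. After multiplying by a central monomial, we may assume that $m=m_\partial-\sum k_{p,i}\pi_{p,i}$. Here $m_\partial$ involves only boundary points, the sum is over punctures, and all $k_{p,i}\ge0$. Let $D$ be the common value of $d^-$.

By eq.\eqref{eq:z}, the bottom part of $z_{p,n-i}$ is $X^{-\pi_{p,i}}$. So, up to a unit, $b'_\ell$ has the same bottom part as
$$
x_\ell=\bigl({\textstyle\prod}\,z_{p,n-i}^{k_{p,i}}\bigr)X^{m_\partial}b_h\ \in\cA .
$$
The $x_\ell$ have distinct leading exponents $h+m_\partial+\sum k_{p,i}\pi_{p,n-i}$, all of degree $-D$. So any non-trivial combination of them has $\deg^+=-D$. By Lem.\ref{lem:sym} it has $\deg^-=D$, which means that the bottom parts do not cancel.
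\end{proof}

\begin{lemma}\label{lem:top}
The top part of any non-zero $f\in\sU_K$ is a finite combination of top parts of the $b'_\ell$.
\end{lemma}

\begin{proof}
If $k$ is a mutable node not on $E$, then $\deg e_k=0$, so $\mathcal{L}_k$ is graded. By Lem.\ref{lem:upper}, the top part $f^{\rm top}$ lies in $\sU_K(\fS_E)$. This equals $\cA_K(\fS_E)$ by Prop.\ref{prop:unpunctured}.

Each $\pi_{p,i}$ of $\fS$ is the sum of those of the boundary points of $\fS_E$ lying over $p$. So $X^mf^{\rm top}\in\cM_+(\fS_E)$ for some $m\in\Pi$. It is then a finite combination of hive basis elements of $\fS_E$. Their indices $h$ are exponents of $X^mf^{\rm top}$, hence are hives of $\fS$.

For such an $h$, the top part of $b_h$ is highest for the cut arcs, by the first step in the proof of Lem.\ref{lem:lead}. Its only hive exponent is $h$, so it is the basis element of $\fS_E$ with index $h$. Therefore $f^{\rm top}$ is the top part of an element $X^{-m}\sum\gamma_hb_h$ of $\cB_K$. Expand this element in the $b'_\ell$, whose top parts are independent.
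\end{proof}

\begin{proof}[Proof of Thm.\ref{thm:main}(2)]
By Prop.\ref{prop:B} and Prop.\ref{prop:unpunctured}, it remains to show $\sU_K\subset\cB_K$ when there are punctures. Let $0\ne f\in\sU_K$ and $N=\deg^-f$. Degrees lie in $\frac1{2n}\ZZ$. So finitely many applications of Lem.\ref{lem:top} give a finite combination $g$ of elements $b'_\ell$ with $d^+(\ell)\ge N$, such that all terms of $f-g$ have degree less than $N$.

Write $g=g'+g''$, where $g'$ collects the terms with $d^-(\ell)\ge N$. All terms of $f'=f-g'\in\sU_K$ have degree at least $N$. We claim that $f'=0$.

Suppose not. Rescale $f'$ and $g''$ by the same scalar, so that $f'$ has coefficients in $O$ and non-zero specialization $\bar f'$. The part of $g''$ of degree at least $N$ equals $f'$. Every $\ell$ occurring in $g''$ has degree at least $N$, and the leading coefficients of the $b'_\ell$ are units. So $g''$ is an $O$-combination of the $b'_\ell$, and has a specialization $\bar g''$.

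By Prop.\ref{prop:classical}, $\bar f'$ is a finite combination of the $b'_\ell$ at $\hq=1$. By Lem.\ref{lem:bottom}, all of these have $d^-(\ell)\ge N$, and hence $d^+(\ell)\ge N$. So $\bar f'-\bar g''$ is a combination of elements $b'_\ell$ with $d^+(\ell)\ge N$, and it has no term of degree at least $N$. Since top parts are independent, the combination is trivial. But every $\ell$ occurring in $\bar g''$ has $d^-(\ell)<N$, so $\bar f'$ and $\bar g''$ have no index in common. Hence $\bar f'=0$, a contradiction.

Thus $f=g'\in\cB_K$. The equality $\cA=\sU^W$ follows because $\cA$ is free over $\cC^W$.
\end{proof}

\section{Consequences and conjectures}

\subsection{Quantum duality maps and quantum cluster algebras}

\begin{proof}[Proof of Thm.\ref{thm:application}]
(2) The $b'_\ell$ form a basis of $\sU$, and each is homogeneous for $\Lambda/\ZZ^\cV$. So those with $\ell\in\ZZ^\cV$ form a basis of $\cO^q_{\rm cl}(\sP)$. Rescale them by units to have leading coefficient $1$; these are the $b_\ell$ of the statement. The assertion at $\hq=1$ follows from Prop.\ref{prop:B}, Prop.\ref{prop:classical} and Shen's theorem.

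(1) For $n=3$, the quantum traces of \cite{K20} and \cite{LY23} agree. We recall the following from \cite{K20,DS} and \cite[\S3.3, \S5.1]{K21}. Non-elliptic webs span the skein algebra. The tropical coordinates identify ${\rm SL}_3$-laminations with $\Lambda$, and the congruent ones, which form the domain of the duality map, with $\ZZ^\cV$. For every $\ell\in\Lambda$, the element $\mathbb{I}^q(\ell)$ is the trace of a non-elliptic web without peripheral loops, multiplied by a monomial in $\cC$. All such products occur. It has coefficients in $R_0$ and highest term $X^\ell$, and all its exponents are congruent to $\ell$ modulo $\ZZ^\cV$.

Peripheral loops have traces in $\cC$, so the $\mathbb{I}^q(\ell)$ span $\cB_K=\sU_K$. Their leading exponents are distinct and their leading coefficients are $1$, so they form an $R_0$-basis of $\sU$. Those with $\ell\in\ZZ^\cV$ form a basis of its part with exponents in $\ZZ^\cV$.
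\end{proof}

\begin{corollary}[the conjecture of Huang and Wang]
Let $\fS$ be connected and triangulable, with no punctures and at least two boundary points. Over $R_0$, the reduced stated ${\rm SL}_n$-skein algebra coincides with both the quantum cluster algebra and the quantum upper cluster algebra of \cite{HW}, with frozen variables inverted.
\end{corollary}

\begin{proof}
The initial torus of \cite{HW} is identified with $\cZ_\Delta$ by \cite{LY23}. As in the proof of Lem.\ref{lem:upper}, its upper cluster algebra is then $\sU$. By \cite{HW}, the image of the skein algebra lies in the cluster algebra, which lies in $\sU$. Now apply Thm.\ref{thm:main}.
\end{proof}

\subsection{Future perspectives}

Three questions are left open. First, the basis in Thm.\ref{thm:application}(2) depends on $\Delta$. We do not prove the positivity or the mapping class group equivariance that the full duality conjecture asks for.

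Second, our action of $W$ on $\sU$ specializes at $\hq=1$ to the action that changes the framings. We expect, but have not proved, that it is the quantum cluster action of \cite{GS19}.

Third, for $\partial\fS=\emptyset$ we have not determined all ground rings over which $\Tr_\Delta$ is injective. We expect that it suffices for the quantum integers $[2],\dots,[n]$ to be invertible.

\begin{thebibliography}{CKKO20}

\bibitem[AK17]{AK} D.G.L. Allegretti and H. Kim, \emph{A duality map for quantum cluster varieties from surfaces}, Adv. Math. 306 (2017), 1164--1208.

\bibitem[APW91]{APW} H.H. Andersen, P. Polo and K. Wen, \emph{Representations of quantum algebras}, Invent. Math. 104 (1991), 1--59.

\bibitem[BFR23]{BFR} S. Baseilhac, M. Faitg and P. Roche, \emph{Unrestricted quantum moduli algebras, III: surfaces of arbitrary genus and skein algebras}, arXiv:2302.00396.

\bibitem[BZ05]{BZ} A. Berenstein and A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005), 405--455.

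\bibitem[BW11]{BW} F. Bonahon and H. Wong, \emph{Quantum traces for representations of surface groups in ${\rm SL}_2(\CC)$}, Geom. Topol. 15 (2011), 1569--1615.

\bibitem[CHW26]{CHW} P. Cao, M. Huang and Z. Wang, \emph{Quantum cluster algebra realization for stated ${\rm SL}_n$-skein algebras and rotation-invariant bases for polygons}, arXiv:2605.12114.

\bibitem[CKKO20]{CKKO} S. Cho, H. Kim, H. Kim and D. Oh, \emph{Laurent positivity of quantized canonical bases for quantum cluster varieties from surfaces}, Commun. Math. Phys. 373 (2020), 655--705.

\bibitem[DM21]{DM} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021), 725--843.

\bibitem[DS24]{DS} D.C. Douglas and Z. Sun, \emph{Tropical Fock-Goncharov coordinates for ${\rm SL}_3$-webs on surfaces I: construction}, Forum Math. Sigma 12 (2024), e5.

\bibitem[FG06]{FG06} V.V. Fock and A.B. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006), 1--211.

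\bibitem[FG09]{FG09} V.V. Fock and A.B. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 865--930.

\bibitem[GLS20]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Quantum cluster algebras and their specializations}, J. Algebra 558 (2020), 411--422.

\bibitem[GS15]{GS15} A.B. Goncharov and L. Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. 202 (2015), 487--633.

\bibitem[GS19]{GS19} A.B. Goncharov and L. Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

\bibitem[HW25]{HW} M. Huang and Z. Wang, \emph{Quantum cluster realization for projected stated ${\rm SL}_n$-skein algebras}, arXiv:2509.25938.

\bibitem[IOS23]{IOS} T. Ishibashi, H. Oya and L. Shen, \emph{$\mathscr{A}=\mathscr{U}$ for cluster algebras from moduli spaces of $G$-local systems}, Adv. Math. 431 (2023).

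\bibitem[K20]{K20} H. Kim, \emph{${\rm SL}_3$-laminations as bases for ${\rm PGL}_3$ cluster varieties for surfaces}, arXiv:2011.14765.

\bibitem[K21]{K21} H. Kim, \emph{Naturality of ${\rm SL}_3$ quantum trace maps for surfaces}, Quantum Topol., DOI 10.4171/QT/214; arXiv:2104.06286.

\bibitem[KW24]{KW} H. Kim and Z. Wang, \emph{Naturality of ${\rm SL}_n$ quantum trace maps for surfaces}, arXiv:2412.16959.

\bibitem[KT99]{KT} A. Knutson and T. Tao, \emph{The honeycomb model of $GL_n(\CC)$ tensor products I: proof of the saturation conjecture}, J. Amer. Math. Soc. 12 (1999), 1055--1090.

\bibitem[LS22]{LS} T.T.Q. L\^e and A.S. Sikora, \emph{Stated ${\rm SL}(n)$-skein modules and algebras}, arXiv:2201.00045.

\bibitem[LY22]{LY22} T.T.Q. L\^e and T. Yu, \emph{Quantum traces and embeddings of stated skein algebras into quantum tori}, Selecta Math. 28 (2022); arXiv:2012.15272.

\bibitem[LY23]{LY23} T.T.Q. L\^e and T. Yu, \emph{Quantum traces for $SL_n$-skein algebras}, arXiv:2303.08082.

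\bibitem[MQ23]{MQ} T. Mandel and F. Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.

\bibitem[M16]{Mu} G. Muller, \emph{Skein and cluster algebras of marked surfaces}, Quantum Topol. 7 (2016), 435--503.

\bibitem[PW91]{PW} B. Parshall and J.-P. Wang, \emph{Quantum linear groups}, Mem. Amer. Math. Soc. 89 (1991), no.~439.

\bibitem[SS17]{SS} G. Schrader and A. Shapiro, \emph{Continuous tensor categories from quantum groups I: algebraic aspects}, arXiv:1708.08107.

\bibitem[S20]{Sh20} L. Shen, \emph{Duals of semisimple Poisson-Lie groups and cluster theory of moduli spaces of $G$-local systems}, Int. Math. Res. Not. 2022, no.~18, 14295--14318.

\bibitem[S22]{Sh22} L. Shen, \emph{Cluster nature of quantum groups}, arXiv:2209.06258.

\bibitem[St65]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965), 49--80.

\end{thebibliography}
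\end{document}
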